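\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=0.9in]{geometry}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\e}{\boldsymbol{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Classification of the periodic Gibbs measures\\ of the Heisenberg and Spin O(N) models}
\author{Claude}
\date{Autonomous unpublished manuscript}

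\begin{document}
\maketitle

\begin{abstract}
We determine all periodic Gibbs measures of the Spin O(N) model in $\Z^d$. For every $N\ge2$, every dimension, every positive temperature and every connected ferromagnetic interaction of finite range, they are the mixtures of the rotations of a single measure. In particular, there is only one when the spontaneous magnetisation vanishes. The main case is $N\geq3$, where the correlations are not known to be monotone in the couplings. It follows that the model has no latent heat for any $N$. For nearest-neighbour interactions and $d\ge3$, it also follows that the magnetisation and the macroscopic loops of the associated loop soup appear at the same temperatures, and do so continuously.
\end{abstract}

\section{Introduction and main results}

The Spin O(N) model is the basic example of a system which breaks a continuous symmetry. Fr\"ohlich, Simon and Spencer \cite{FSS} proved that it is magnetised at low temperature when $d\ge3$, so that it has at least a sphere of distinct phases. One expects this sphere to contain \emph{all} the translation-invariant ergodic phases at every temperature, and to collapse to a point when the magnetisation vanishes. We prove this for every $N\ge2$. We first review what is known for the various values of $N$, and then give the definitions and the statements.

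\paragraph{Ising and XY models.}
For $N=1$ the translation-invariant Gibbs measures are the mixtures of the plus and minus states. Lebowitz \cite{Leb} proved this outside a countable set of temperatures. The exceptions were removed by Bodineau \cite{Bod} and by Aizenman, Duminil-Copin and Sidoravicius \cite{ADS}, and Raoufi \cite{Rao} treated general ferromagnetic interactions. For $N=2$ the classification is known at the temperatures where the free energy is differentiable \cite{MMP,FP}, see also \cite{BFL}. The continuity of the XY transition in $d\ge3$ is listed as open in \cite{DL}. All these results rely on the inequalities of Griffiths and Ginibre.

\paragraph{Three or more components.}
For $N\ge3$ Ginibre's general inequalities fail \cite{Syl}, and only partial substitutes are available for $N=3,4$ \cite{Dun76}. Garban and de Montgolfier \cite{GM} recently obtained local regularity results for low-temperature Gibbs measures. We know of no published classification at any temperature in the ordered phase, even for the Heisenberg model ($N=3$). Symmetry and reflection positivity alone cannot give one, since some non-linear ferromagnetic interactions with both properties have first-order transitions \cite{vES}.

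\paragraph{Random walk loop soups.}
The model can be represented as a soup of interacting random walk loops \cite{BFS}. Benassi and Ueltschi \cite{BU} proved that long loops occur when $N=2$. Quitmann and Taggi \cite{QT} proved that, for $N\ge2$, $d\ge3$ and sufficiently low temperature, there are loops with length proportional to the volume. Their theorem covers a much larger class of soups, but it does not locate the onset of these loops. For the Spin O(N) soup our classification shows that they occur exactly when the spin system is magnetised.

\subsection{Definitions}

Fix $N\ge2$ and $d\ge1$. The spins $\varphi_x=(\varphi_x^1,\dots,\varphi_x^N)$ take values in the unit sphere $\Sp$, equipped with its uniform probability measure. Superscripts on vectors always denote components. An \emph{interaction} is an even function $J:\Z^d\to[0,\infty)$ which vanishes at the origin $o$ and whose support is finite and generates $\Z^d$. We write $J_{xy}=J(x-y)$, and $x\sim y$ if $J_{xy}>0$. For $\beta>0$, we let $\langle\cdot\rangle_{L}$ be the probability measure on spin configurations of the torus $\T_L=\Z^d/L\Z^d$ with density proportional to
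\[
\exp\Big(\beta\sum_{\{x,y\}}J_{xy}\,\varphi_x\cdot\varphi_y\Big).
\]
A \emph{Gibbs measure} is a solution of the corresponding DLR equations in $\Z^d$. It is \emph{periodic} if it is invariant under a finite-index subgroup of the translations $\tau_x$. We denote by $\G_\beta$ the set of translation-invariant Gibbs measures. Each of them is a mixture of ergodic elements of $\G_\beta$.

A \emph{local function} is a real continuous function of finitely many spins. For such a function $V$ we set
\[
p(V):=\lim_{L\to\infty}L^{-d}\log\Big\langle\exp\sum_{x\in\T_L}\tau_xV\Big\rangle_L .
\]
The limit exists. It is unchanged if we replace $\T_L$ by the box $\Lambda_L=\{0,\dots,L-1\}^d$ and $\langle\cdot\rangle_L$ by a Gibbs measure, and the convergence is uniform in that measure. Since the elements of $\G_\beta$ are the tangent functionals to the pressure \cite[Chapters 15 and 16]{Geo},
\begin{equation}\label{eq:var}
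p(V)\ \ge\ \lim_{\eps\downarrow0}\frac{p(\eps V)}{\eps}\ =\ \max_{\mu\in\G_\beta}\mu(V).
\end{equation}
The \emph{spontaneous magnetisation} is $m^*=m^*(\beta):=\lim_{h\downarrow0}p(h\varphi_o^1)/h$. Finally, we write $M_r:=r^{-d}\sum_{x\in\Lambda_r}\varphi_x$.

\subsection{Main result about the Gibbs measures}

Our main theorem states that an ergodic Gibbs measure is determined by the direction of its magnetisation.

\begin{theorem}\label{thm:main}
Let $N\ge2$, $d\ge1$, $\beta>0$, and let $J$ be an interaction. There exist weakly mixing measures $\mu_\beta^u\in\G_\beta$, $u\in\Sp$, with the following properties.
\begin{enumerate}[(i)]
\item $\mu^u_\beta(\varphi_o)=m^*(\beta)\,u$, and each $\Theta\in O(N)$ maps $\mu_\beta^u$ to $\mu_\beta^{\Theta u}$.
\item Every periodic Gibbs measure equals $\int\mu^u_\beta\,\pi(du)$ for some probability measure $\pi$ on $\Sp$.
\item If $m^*(\beta)=0$, then $\mu_\beta^u$ does not depend on $u$, so the periodic Gibbs measure is unique.
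\end{enumerate}
\end{theorem}

The proof does not use reflection positivity. The next theorem collects the consequences for the nature of the phase transition. We let $\bar\mu_\beta$ be the uniform mixture of the measures $\mu_\beta^u$.

\begin{theorem}\label{thm:cont}
Under the same assumptions the following statements hold.
\begin{enumerate}[(i)]
\item The free energy is continuously differentiable in $\beta\in(0,\infty)$. The measures $\langle\cdot\rangle_L$ converge weakly to $\bar\mu_\beta$, which depends continuously on $\beta$.
\item For every $O(N)$-invariant local function $F$ and every $\eta>0$ there is $c>0$ such that, for all large $L$ and every Gibbs measure $\mu$, periodic or not,
\[
\mu\Big(\Big|L^{-d}\sum_{x\in\Lambda_L}\tau_xF-\bar\mu_\beta(F)\Big|>\eta\Big)\le e^{-cL^d}.
\]
\item If $d\ge3$ and $J(x)=\mathbf 1_{\{|x|=1\}}$, then $m^*(\beta)$ and $\mu^u_\beta$ are continuous in $\beta$, and $\langle|M_L|^2\rangle_L\to m^*(\beta)^2$ along even $L$. In particular, $m^*$ vanishes at $\beta_c:=\inf\{\beta:m^*(\beta)>0\}$.
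\end{enumerate}
\end{theorem}

We now turn to loops. Following \cite{QT}, consider finite sequences $(\ell_1,\dots,\ell_n)$ of rooted oriented nearest-neighbour loops in $\T_L$. Let $|\ell_i|$ be their lengths, and let $n_x$ be their total number of visits to $x$. We denote by $E_{L,\beta}$ the expectation obtained by normalising the weights
\[
\frac1{n!}\prod_{i=1}^n\frac{N\beta^{|\ell_i|}}{2|\ell_i|}\prod_{x\in\T_L}U(n_x),\qquad U(k):=\frac{\Gamma(N/2)}{2^k\,\Gamma(N/2+k)} .
\]

\begin{theorem}\label{thm:loops}
Let $N\ge2$, $d\ge3$ and $J(x)=\mathbf 1_{\{|x|=1\}}$. For every $\beta>0$, the quantity $L^{-2d}E_{L,\beta}\big(\sum_i|\ell_i|^2\big)$ converges along even $L$. The limit is continuous in $\beta$, and it is positive if and only if $m^*(\beta)>0$.
\end{theorem}

We do not prove that $m^*$ is monotone in $\beta$, or that correlations decay exponentially for all $\beta<\beta_c$. Nor do we classify the non-periodic Gibbs measures.

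\paragraph{Paper organisation and proof structure.}
In Section \ref{sec:zeros} we establish our main tool, a zero-free region of Lee--Yang type. For $N=2,3$ such regions go back to Dunlop \cite{Dun79}, see also Lieb and Sokal \cite{LS}. Kozitsky \cite{Koz} proved a Lee--Yang theorem for chains with even $N$. We know of no published statement which covers our needs, so we include a proof. In Section \ref{sec:cov} we deduce that the two-point function of one component controls all covariances of local polynomials.

Section \ref{sec:mag} contains the main idea. To first order, \emph{antiferromagnetic} pair perturbations of any range can be imitated by perturbations which keep the Lee--Yang property. A perturbation which penalises $|M_r|^2$ would then create a singularity at a positive value of the field, unless all ergodic measures have magnetisation of the same length. In Section \ref{sec:max} we show that only one measure has magnetisation of this length in a given direction. Theorems \ref{thm:main} and \ref{thm:cont} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:loops} in the appendix.

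\section*{Notation}
\begin{center}
\begin{tabular}{ll}
$\e_1,\dots,\e_N$ & standard basis of the spin space\\
$z\cdot z'$ & the bilinear form $\sum_az^az'^a$, also for complex vectors\\
$z^\perp$ & the vector $z$ with its first component removed\\
$Y_x$ & the vector $(\varphi_x^3,\dots,\varphi_x^N)$, which is absent if $N=2$\\
$Q_y$ & the function $\varphi_o\cdot\varphi_y$\\
$\Cov_\nu(F,F')$ & $\nu(FF')-\nu(F)\nu(F')$, with no complex conjugation\\
$G_\nu(A,B)$ & $\sum_{x\in A,\,y\in B}\nu(\varphi_x^1\varphi_y^1)$
\end{tabular}
\end{center}
The constants $C$ may change between occurrences and never depend on the volume. We often use Hurwitz's theorem: on a connected open subset of $\C^n$, a locally uniform limit of zero-free holomorphic functions is either zero-free or identically zero.

\section{Zero-free region}\label{sec:zeros}

In this section we show that a class of Gaussian averages has no zeros in a tube. For $n\ge2$ we define
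\[
\mathcal C_n:=\{w\in\R^n:w^1>|w^\perp|\},\qquad
\Omega_n:=\{z\in\C^n:\Re z^1>|\Im z^\perp|\}.
\]
The linear map $\iota(w):=(w^1,iw^\perp)$ sends $\mathcal C_n+i\R^n$ onto $\Omega_n$. We write $\Omega=\Omega_N$ and $\mathcal K:=\iota(\overline{\mathcal C_N})$. Note that $\Omega+\overline\Omega\subset\Omega$, and that $\zeta\mathcal K\subset\overline\Omega$ whenever $\Re\zeta\ge0$.

The first lemma is a version in several variables of a classical property of the heat flow, see de Bruijn \cite{dB}.

\begin{lemma}\label{lem:heat}
If a polynomial $f$ has no zeros in $\Omega_n$, then neither has $e^{t\Delta}f$ for any $t\ge0$.
\end{lemma}

\begin{proof}
We use the coordinates $w=\iota^{-1}(z)$. The domain becomes $\{D>0\}$, where $D(w):=\Re w^1-|\Re w^\perp|$ is Lipschitz and superadditive. The Laplacian becomes $\partial_1^2-\sum_{a\ge2}\partial_a^2$. By Hurwitz's theorem it suffices to treat
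\[
\mathcal L:=c^2\partial_1^2-\sum_{a\ge2}\partial_a^2,\qquad c>1 .
\]
Set $f_t:=e^{t\mathcal L}f$ and $\lambda(t):=\sup(\{0\}\cup\{D(w):f_t(w)=0\})$, so that $\lambda(0)=0$.

If a polynomial $q$ of degree at most $k$ has no zeros in the ball of radius $r$ around $w$, then restricting to lines gives $|q|\le2^k|q(w)|$ on that ball. Hence $|\partial^\alpha q(w)|\le Cr^{-|\alpha|}|q(w)|$. We apply this to the finite series $f_{t+s}=\sum_js^j\mathcal L^jf_t/j!$ and obtain $\lambda(t+s)\le\lambda(t)+C|s|^{1/2}$, for $s$ of either sign. Thus $\lambda$ is finite and continuous.

Suppose that $\lambda(t_1)>0$ for some $t_1>0$, and fix $0<\kappa<\lambda(t_1)/t_1$. Let $t_0$ maximise $\lambda(t)-\kappa t$ on $[0,t_1]$. Then $t_0>0$, $\lambda(t_0)>0$, and $\lambda(t_0-s)\le\lambda(t_0)-\kappa s$ for $s\in[0,t_0]$. Choose zeros $w_j$ of $f_{t_0}$ with $D(w_j)\to\lambda(t_0)$. After normalisation, a subsequence of the polynomials $f_{t_0}(w_j+\cdot)$ converges to a polynomial $F\not\equiv0$ with $F(0)=0$. By superadditivity and Hurwitz's theorem,
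\begin{equation}\label{eq:touch}
F_s:=e^{-s\mathcal L}F\ \text{ has no zeros in }\{D>-\kappa s\},\qquad 0\le s\le t_0 .
\end{equation}
Factorising in the first variable shows that $\Re(\partial_1F_s/F_s)\ge0$ on this set. So $\partial_1F_s$ is either zero-free there or identically zero, and \eqref{eq:touch} is inherited by $\partial_1F$ unless $\partial_1F\equiv0$. The polynomial $\zeta\mapsto F(\zeta\e_1)$ is not identically zero. Differentiating repeatedly and normalising, we may therefore assume that $F(0)=0$ and $\partial_1F(0)=1$.

Let $\ell$ and $q$ be the linear and quadratic parts of $F$. By Hurwitz's theorem $\ell$ has no zeros in $\{D>0\}$. It is therefore real on $\R^n$ and positive on $\mathcal C_n$. We claim that
\begin{equation}\label{eq:signs}
\Re q(u)\ge0\ \text{ for }u\in\mathcal C_n,\qquad \Re q(v)\le0\ \text{ for }v\in\R^n\cap\ker\ell .
\end{equation}
Indeed, $F(\zeta u)=\zeta\ell(u)\prod_j(1+\zeta/r_j)$ with $\Re r_j\ge0$, which gives the first inequality. For small real $s$, the polynomial $\zeta\mapsto F(\zeta\e_1+isv)$ has a zero at $s^2q(v)+O(s^3)$. Its real part cannot be positive, which gives the second.

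The real kernel of $\ell$ does not meet $\pm\mathcal C_n$. Hence the quadratic form $c^{-2}(w^1)^2-|w^\perp|^2$ is negative definite on it. This form thus has an orthonormal basis with $v_2,\dots,v_n\in\ker\ell$ and $v_1\in\mathcal C_n$. In this basis $\mathcal L=\partial_{v_1}^2-\sum_{a\ge2}\partial_{v_a}^2$, so \eqref{eq:signs} gives $\Re\mathcal LF(0)\ge0$. But $\zeta\mapsto F_s(\zeta\e_1)$ has a zero at $s\mathcal LF(0)+O(s^2)$. This contradicts \eqref{eq:touch} for small $s>0$.
\end{proof}

The product formula for the Bessel function of order $N/2-1$ reads
\begin{equation}\label{eq:product}
\Phi(z):=\int_{\Sp}e^{z\cdot\varphi}\,d\varphi=\prod_{k\ge1}\phi_k(z),\qquad\phi_k(z):=1+t_k\,z\cdot z ,
\end{equation}
where $t_k\downarrow0$ are the inverse squares of its positive zeros. It will be essential that the next proposition allows the factors at a given site to have different arguments.

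\begin{proposition}\label{prop:LY}
Let $\mathcal V$ be a finite set. Let $(g_\alpha)$ be finitely many independent standard Gaussian vectors, each in $\R^N$ or in $\R^2\times\{0\}$. Let $a_\alpha(x,k)\ge0$ be bounded coefficients, and let $b_x\in\R^N$ satisfy $b_x^1=0$. Then the entire function
\[
f(z):=\E\prod_{x\in\mathcal V}\prod_{k\ge1}\phi_k\Big(z_x+b_x+\sum_\alpha a_\alpha(x,k)g_\alpha\Big)
\]
has no zeros in $\Omega^{\mathcal V}$, and
\begin{equation}\label{eq:pick}
\Re\frac{u\cdot\nabla f(z)}{f(z)}\ge0\qquad\text{for all }z\in\Omega^{\mathcal V},\ u\in\mathcal K^{\mathcal V}.
\end{equation}
\end{proposition}

\begin{proof}
Write $z\in\Omega$ as $\iota(a+ib)$ with $a\in\mathcal C_N$ and $b\in\R^N$. With $[a,b]:=a^1b^1-a^\perp\cdot b^\perp$ we have $z\cdot z=[a,a]-[b,b]+2i[a,b]$. If $[a,b]=0$, then $[b,b]\le0$ and $z\cdot z>0$. Hence $\phi_k$ has no zeros in $\Omega$.

Let $I=\mathcal V\times\{1,\dots,K\}$. Suppose that a polynomial $q$ has no zeros in $\Omega^I$, and let $a\in[0,\infty)^I$ and $z\in\Omega^I$. For small $\eps>0$ the polynomial
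\[
\zeta\mapsto q\big((z_j+a_j(\zeta-\eps\e_1))_{j\in I}\big)
\]
has no zeros in $\Omega$, and hence none in $\Omega_2\times\{0\}$. Lemma \ref{lem:heat}, evaluated at $\zeta=\eps\e_1$, shows that $\E\, q((z_j+a_jg_\alpha)_{j})\neq0$.

We start from $\prod_{(x,k)\in I}\phi_k(z_{x,k})$, apply this once for each $\alpha$, and then set $z_{x,k}=z_x+b_x$. The result is the polynomial $f_K$ obtained from $f$ by keeping only the factors with $k\le K$. Thus $f_K$ has no zeros in $\Omega^{\mathcal V}$. It satisfies \eqref{eq:pick}, because $\zeta\mapsto f_K(z+\zeta u)$ has no zeros with $\Re\zeta\ge0$.

By \eqref{eq:product}, any product of terms $|\phi_k(z_k)|$ over distinct $k$ is at most $\exp(\sup_k|z_k|)$. Dominated convergence then gives $f_K\to f$ locally uniformly. Since $f>0$ at real points, Hurwitz's theorem concludes the proof.
\end{proof}

\section{Covariance inequality}\label{sec:cov}

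In this section we prove the inequality which replaces monotonicity in our arguments. The idea of deriving correlation inequalities from a zero-free region goes back to Newman \cite{New} and Dunlop and Newman \cite{DN}.

\begin{definition}
A probability measure $\nu$ on $(\Sp)^{\mathcal V}$, with $\mathcal V$ finite, is \emph{admissible} if its density is proportional to
\[
\exp\Big(\sum_{\{x,y\}}K_{xy}\,\varphi_x\cdot\varphi_y+\sum_x\big(h_x\varphi_x^2+k_x\cdot Y_x-s_x|Y_x|^2\big)\Big)
\]
for some $K_{xy},h_x,s_x\ge0$ and $k_x\in\R^{N-2}$.
\end{definition}

The Laplace transform $f(z)=\nu(\exp\sum_xz_x\cdot\varphi_x)$ of an admissible measure is a constant multiple of a function as in Proposition \ref{prop:LY}. Indeed, $e^{K\varphi_x\cdot\varphi_y}$ is proportional to $\E e^{\sqrt K g\cdot(\varphi_x+\varphi_y)}$ with $g$ Gaussian in $\R^N$, and $e^{-s|Y_x|^2}$ is proportional to $\E e^{\sqrt{2s}\,g\cdot\varphi_x}$ with $g$ Gaussian in $\R^2\times\{0\}$.

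An admissible measure is invariant under $\varphi^1\mapsto-\varphi^1$. Let $\mathcal R$ be the generator of simultaneous rotations of the first two components, with $\mathcal R\varphi^1_x=\varphi^2_x$ and $\mathcal R\varphi_x^2=-\varphi_x^1$. Integration by parts gives the Ward identity
\begin{equation}\label{eq:ward}
\nu(\mathcal RF)=\sum_yh_y\,\nu(F\varphi_y^1),\qquad\text{and in particular}\qquad \nu(\varphi_x^2)=\sum_yh_y\,\nu(\varphi_x^1\varphi_y^1).
\end{equation}

\begin{proposition}\label{prop:cov}
Let $\nu$ be admissible. Then $\nu(\varphi^1_x\varphi^1_y)\ge0$ for all $x,y$. Moreover, if $F$ and $F'$ are polynomials in the spins of $A$ and $B$ respectively, then
\[
|\Cov_\nu(F,F')|\le C\,G_\nu(A,B).
\]
The sets $A$ and $B$ may overlap. The constant depends only on $N$, $|A|$, $|B|$ and on the degrees and coefficients of $F$ and $F'$.
\end{proposition}

\begin{proof}
Take $u\in\mathcal K^A$ and $u'\in\mathcal K^B$ with all first components at most one. We set
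\[
X:=\sum_{x\in A}u_x\cdot\varphi_x,\qquad X':=\sum_{y\in B}u'_y\cdot\varphi_y,\qquad W(s,s'):=\log\nu\big(e^{-i(sX+s'X')}\big).
\]
Since $X$ and $X'$ are bounded, $W$ is holomorphic for $|s|,|s'|<r$, where $r>0$ depends only on $|A|$ and $|B|$. It is real for real arguments, by the symmetry $\varphi^1\mapsto-\varphi^1$.

Fix $s\in(-r,r)$. The function $s'\mapsto-\partial_sW(s,s')$ extends meromorphically to $\C$, as $i\,u\cdot\nabla f/f$ evaluated at $-i(su+s'u')$. This point lies in $\overline\Omega^{\mathcal V}$ when $\Im s'>0$. By \eqref{eq:pick} and continuity, the function has non-negative imaginary part in the upper half-plane away from its poles, and so it has no poles there. It is also real and analytic on $(-r,r)$. Its Nevanlinna representation therefore gives
\[
\Gamma(s,s'):=-\partial_s\partial_{s'}W(s,s')=a_s+\int_{|t|\ge r}\frac{\rho_s(dt)}{(t-s')^2},
\]
with $a_s\ge0$ and $\rho_s$ a non-negative measure. On the real square $[-r/2,r/2]^2$ we deduce that
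\[
\Gamma\ge0,\qquad|\partial_{s'}^j\Gamma|\le(j+1)!\,(2/r)^j\,\Gamma .
\]
By symmetry the same bound holds for $\partial_s^j\Gamma$.

The case $j=1$ gives $\Gamma\le e^4\Gamma(0,0)$ on the square. So every pure derivative of $\Gamma$ is bounded there by a constant times $\Gamma(0,0)$. Multiply $\Gamma$ by a fixed smooth cut-off which is supported in the square and equals one near the origin. Integrating by parts in either variable, the Fourier transform of the product is at most $C_j\Gamma(0,0)(1+|\xi|)^{-j}$ in absolute value, for every $j$. By Fourier inversion, each mixed derivative of $\Gamma$ at the origin is also bounded by a constant times $\Gamma(0,0)$.

Now $\Gamma(0,0)=\Cov_\nu(X,X')$ is bilinear in $(u,u')$, and we have shown that it is non-negative on $\mathcal K^A\times\mathcal K^B$. This contains the first claim. Since $2\e_1-u_x$ and $2\e_1-u'_y$ belong to $\mathcal K$, it also gives $\Gamma(0,0)\le4G_\nu(A,B)$.

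Thus each joint cumulant involving both $X$ and $X'$ is bounded by $CG_\nu(A,B)$, with $C$ depending on its order. The same follows for $\Cov_\nu(X^i,(X')^j)$, which is a sum of products of bounded cumulants, each product containing a mixed one. Finally, $\iota^{-1}(u)$ ranges over a set with non-empty interior in $(\R^N)^A$. Hence the powers $X^i$ span all polynomials in the spins of $A$. The same holds for $B$, and the proof is complete.
\end{proof}

\section{Magnetisation of the ergodic measures}\label{sec:mag}

The goal of this section is the following result.

\begin{theorem}\label{thm:mag}
Every ergodic $\mu\in\G_\beta$ satisfies $|\mu(\varphi_o)|=m^*$.
\end{theorem}

For a local function $V$ and $h>0$ we define
\[
P_V(h):=\max_{\mu\in\G_\beta}\mu(V+h\varphi_o^1).
\]
Let $\mathcal H$ be the set of functions $P:(0,\infty)\to\R$ which extend holomorphically to $\{\Re h>0\}$ with $\Re P'\ge0$. We will show that $P_V\in\mathcal H$ for every pair potential $V$, whatever its signs.

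\begin{lemma}\label{lem:closed}
If $P_n\in\mathcal H$ converge pointwise to $P:(0,\infty)\to\R$, then $P\in\mathcal H$.
\end{lemma}

\begin{proof}
The derivatives $P_n'$ form a normal family. By the mean value theorem there are $h_n\in[1,2]$ such that $P_n'(h_n)$ is bounded. Hence a subsequence of $P_n'$ converges locally uniformly to a holomorphic function with non-negative real part, and $P$ is a primitive of it.
\end{proof}

\subsection{Perturbations which preserve the zero-free region}

We view each spin as a sum of pieces, one for each factor in \eqref{eq:product}, in loose analogy with the construction of Simon and Griffiths \cite{SG}. We then couple a spin $\varphi_w$ to all the pieces of $\varphi_o$ except the $k$-th. To describe the effect of this coupling, we set
\[
H_x:=\beta\sum_yJ_{xy}\varphi_y,\qquad\gamma:=\beta\sum_yJ(y),\qquad A_k:=\E\,(\nabla\log\phi_k)\big(H_o+\gamma\varphi_o+\sqrt\gamma\,g\big),
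\]
where $g$ is a standard Gaussian vector in $\R^N$. Since $\nabla\log\phi_k(z)=2t_kz/(1+t_k|z|^2)$ for real $z$,
\begin{equation}\label{eq:Ak}
\frac{A_k}{2t_k}\longrightarrow H_o+\gamma\varphi_o\qquad\text{uniformly in }\varphi,\text{ as }k\to\infty .
\end{equation}
We call $V$ \emph{elementary} if it is a finite sum
\begin{equation}\label{eq:elem}
V=\sum_ya_yQ_y+\sum_{j=1}^nc_j\,\varphi_{w_j}\cdot(\varphi_o-A_{k_j}),
\end{equation}
where $c_j\ge0$, $w_j\ne o$, $k_j\geq 1$, and the real numbers $a_y$ are non-negative unless $y=o$ or $y\sim o$. The elementary functions form a convex cone.

\begin{proposition}\label{prop:elem}
If $V$ is elementary, then $P_V\in\mathcal H$.
\end{proposition}

\begin{proof}
Let $L$ be large, let $\eps>0$ be small, and put $\kappa:=\eps^{1/3}$. The error terms below may depend on $V$ and $h$, but they are uniform in $L$ and $\varphi$. For distinct $x,y\in\T_L$, the coupling
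\[
K_{xy}:=\beta J_{xy}+\eps(a_{x-y}+a_{y-x})
\]
is non-negative. We take independent standard Gaussian vectors $g_{\{x,y\}}$ and $g_{x,j}$ in $\R^N$ and set
\begin{gather*}
\eta'_x:=\eps h\e_1+\sum_{y\ne x}\sqrt{K_{xy}}\,g_{\{x,y\}}+\kappa\sum_jg_{x-w_j,j},\\
\eta_x:=\eta_x'+\kappa^2\sum_jc_jg_{x,j},\qquad
\eta_{x,k}:=\eta'_x+\kappa^2\sum_{j:\,k_j\ne k}c_jg_{x,j}.
\end{gather*}
Define
\[
Z(h):=\E\prod_{x\in\T_L}\prod_{k\geq1}\phi_k(\eta_{x,k}).
\]
Every Gaussian vector enters every argument with a non-negative coefficient. Hence $\log Z\in\mathcal H$ by Proposition \ref{prop:LY}.

We now evaluate $Z(h)$ for real $h$, where all the factors are positive. We have
\[
Z(h)=\E\Big[e^{\sum_xR_x}\prod_x\Phi(\eta_x)\Big],\qquad R_x:=\sum_k\big(\log\phi_k(\eta_{x,k})-\log\phi_k(\eta_x)\big),
\]
and only $k\in\{k_1,\dots,k_n\}$ contribute to $R_x$. We write each $\Phi$ as an integral over a spin and complete the squares. Since $|\varphi_x|=1$, this gives
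\begin{equation}\label{eq:Zspin}
Z(h)=C_{L,\eps}\int\exp\Big(\sum_{\{x,y\}}K_{xy}\varphi_x\cdot\varphi_y+\eps\sum_{x,j}c_j\,\varphi_x\cdot\varphi_{x+w_j}+\eps h\sum_x\varphi_x^1\Big)\,\E_\varphi\big[e^{\sum_xR_x}\big]\,d\varphi ,
\end{equation}
where $C_{L,\eps}>0$ does not depend on $h$. Under $\E_\varphi$ the Gaussian vectors are still independent with identity covariance, and their means are
\[
\E_\varphi g_{\{x,y\}}=\sqrt{K_{xy}}\,(\varphi_x+\varphi_y),\qquad\E_\varphi g_{x,j}=\kappa\varphi_{x+w_j}+\kappa^2c_j\varphi_x .
\]

The first and second derivatives of $\log\phi_k$ are bounded on $\R^N$. Therefore
\begin{equation}\label{eq:R}
|R_x|\le C\kappa^2\sum_j|g_{x,j}|,\qquad
R_x=-\kappa^2\sum_jc_j\,g_{x,j}\cdot\nabla\log\phi_{k_j}(\eta_x')+O\Big(\kappa^4\sum_j|g_{x,j}|^2\Big).
\end{equation}
Because $w_j\ne o$, the vector $\eta_x'$ is independent of $(g_{x,j})_j$. Under $\E_\varphi$ it is Gaussian, with mean $H_x+\gamma\varphi_x+O(\kappa^2)$ and covariance $\gamma+O(\kappa^2)$ times the identity. Thus
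\begin{equation}\label{eq:meanR}
\E_\varphi R_x=-\eps\sum_jc_j\,\tau_x(\varphi_{w_j}\cdot A_{k_j})+O(\kappa^4).
\end{equation}

We can split $\T_L$ into $q$ classes, with $q$ independent of $L$ and $\eps$, so that the variables $R_x$ in one class depend on disjoint sets of Gaussian vectors. The inequalities of Jensen and H\"older give
\begin{equation}\label{eq:holder}
0\le\log\E_\varphi e^{\sum_xR_x}-\sum_x\E_\varphi R_x\le\frac1q\sum_x\log\E_\varphi e^{q(R_x-\E_\varphi R_x)}\le C\kappa^4L^d .
\end{equation}
For the last step we used $e^t\le1+t+t^2e^{|t|}$ and the first bound in \eqref{eq:R}.

We insert \eqref{eq:meanR} and \eqref{eq:holder} in \eqref{eq:Zspin}. For a constant $C'_{L,\eps}$ independent of $h$, we obtain
\[
\frac{\log Z(h)}{\eps L^d}-C'_{L,\eps}=\frac1{\eps L^d}\log\Big\langle\exp\Big(\eps\sum_x\tau_x(V+h\varphi_o^1)\Big)\Big\rangle_L+O(\eps^{1/3}).
\]
The left-hand side belongs to $\mathcal H$. The first term on the right is $1$-Lipschitz in $h$, so it converges locally uniformly to $p(\eps(V+h\varphi^1_o))/\eps$ as $L\to\infty$. We let $\eps\to0$, with $L=L(\eps)$ growing fast enough. By \eqref{eq:var} the right-hand side converges pointwise to $P_V$, and Lemma \ref{lem:closed} concludes the proof.
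\end{proof}

\subsection{Antiferromagnetic perturbations}

In \eqref{eq:elem} the only pair couplings which may be decreased are those between neighbours. The next proposition removes this restriction, one step at a time.

\begin{proposition}\label{prop:pair}
For every finite sum $V=\sum_ya_yQ_y$ with real coefficients, $P_V\in\mathcal H$.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the set of local functions which can be approximated by elementary ones in the seminorm $\sup_{\mu\in\G_\beta}|\mu(\cdot)|$. This is a closed convex cone. By Proposition \ref{prop:elem} and Lemma \ref{lem:closed}, $P_V\in\mathcal H$ for all $V\in\mathcal A$. The cone contains every $Q_y$, and it contains $-Q_y$ when $y=o$ or $y\sim o$.

Suppose that $w\ne o$ and $-Q_w\in\mathcal A$. Adding the elementary function $\varphi_w\cdot(\varphi_o-A_k)$, we find that $-\varphi_w\cdot A_k\in\mathcal A$ for every $k$. By \eqref{eq:Ak}, the cone then contains $-\varphi_w\cdot(H_o+\gamma\varphi_o)$. Under any translation-invariant measure this function has the same mean as
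\[
-\beta\sum_yJ(y)\,Q_{w-y}-\gamma Q_w .
\]
We can cancel all but one of these terms by adding positive multiples of the functions $Q_z$. Hence $-Q_{w-y}\in\mathcal A$ for every $y\sim o$. Since the support of $J$ generates $\Z^d$, we conclude that $-Q_w\in\mathcal A$ for all $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mag}]
Let $S$ be the set of values of $|\mu(\varphi_o)|$ over ergodic $\mu\in\G_\beta$. By \eqref{eq:var} and rotation invariance, $\sup S=m^*$.

On $\G_\beta$ the function $-|M_r|^2$ has the same mean as a linear combination of the functions $Q_y$. Hence $P_{-|M_r|^2}\in\mathcal H$. The maximum defining this function may be restricted to ergodic measures. For such a measure, $\mu(|M_r|^2)\ge|\mu(\varphi_o)|^2$, and the two sides agree in the limit $r\to\infty$. Using rotation invariance again, we obtain
\[
\lim_{r\to\infty}P_{-|M_r|^2}(h)=\sup_{s\in S}\,(hs-s^2).
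\]
By Lemma \ref{lem:closed} the right-hand side is analytic on $(0,\infty)$. It equals $hm^*-(m^*)^2$ for $h>2m^*$, and hence for all $h>0$. Letting $h\downarrow0$ gives $\inf S=m^*$.
\end{proof}

\section{Measures with maximal magnetisation}\label{sec:max}

In this section we study the set
\[
\G_\beta^*:=\{\mu\in\G_\beta:\mu(\varphi_o^2)=m^*\}.
\]
We take the magnetisation along $\e_2$ so that the relevant finite-volume measures are admissible.

Let $\langle\cdot\rangle_{L,h}$ be the torus measure with the additional weight $\exp(h\sum_x\varphi_x^2)$. For each $h>0$ let $\mu_h$ be a limit point of these measures as $L\to\infty$. We fix a sequence $h\downarrow0$ along which $\mu_h$ converges, and we call the limit $\mu^+$. It belongs to $\G_\beta$. By convexity $\mu_h(\varphi_o^2)\ge p(h\varphi_o^2)/h\ge m^*$, so $\mu^+\in\G_\beta^*$.

\begin{theorem}\label{thm:unique}
$\G^*_\beta=\{\mu^+\}$.
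\end{theorem}

We first identify the energy and the law of $Y=(Y_x)_x$. Given $Y$, the first two components form an XY model, which we treat afterwards.

\subsection{The energy and the last $N-2$ components}

Let $V$ be a function of one of the two forms
\begin{equation}\label{eq:types}
V=tQ_y\quad(y\sim o,\ |t|\le\beta J(y)),\qquad\qquad V=-\sum_{x\in B}|Y_x-k_x|^2\quad(B\text{ finite},\ k_x\in\R^{N-2}).
\end{equation}
In the first case we put $B=\{o,y\}$. Let $\Psi:=e^V$ and $\Psi_x:=\tau_x\Psi$. For $\delta\geq0$, we denote by $\langle\cdot\rangle_{L,h,\delta}$ the probability measure obtained from $\langle\cdot\rangle_{L,h}$ by inserting the weight $\prod_x(1+\delta\Psi_x)$.

The next lemma states that this weight has little effect when $\delta$ is small compared with $h$. It rests on a bound on a sum of influences. For discrete spins, such bounds were derived from zero-free regions in \cite{CLV}.

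\begin{lemma}\label{lem:influence}
For every polynomial $F$ in finitely many spins there is $C=C(F,V)$ such that, for all $h,\delta>0$ and all large $L$,
\[
\big|\langle F\rangle_{L,h,\delta}-\langle F\rangle_{L,h}\big|\le C\delta/h .
\]
\end{lemma}

\begin{proof}
Let $A$ be the set of sites on which $F$ depends. For $S\subset\T_L$, let $\nu_S$ be obtained from $\langle\cdot\rangle_{L,h}$ by inserting the weight $\prod_{x\in S}\Psi_x$. Fix $x\notin S$. For $s\in[0,1]$, let $\nu^s$ be obtained from $\nu_S$ by inserting $e^{s\tau_xV}$. All these measures are admissible, with $h_y=h$ at every site.

Set $G(s):=G_{\nu^s}(A,B+x)$. Since $\nu^s(\varphi^1_a)=0$,
\[
G'(s)=\sum_{a\in A,\ b\in B+x}\Cov_{\nu^s}\big(\varphi_a^1,\varphi_b^1\,\tau_xV\big)-\nu^s(\tau_xV)\,G(s).
\]
Proposition \ref{prop:cov} gives $|G'|\le CG$, and hence $G(s)\le CG(0)$. The same proposition gives
\[
\Big|\frac{d}{ds}\nu^s(F)\Big|=|\Cov_{\nu^s}(F,\tau_xV)|\le CG(s).
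\]
We integrate in $s$, sum over $x$ and use \eqref{eq:ward}. Uniformly in $S$, this yields
\begin{equation}\label{eq:influence}
\sum_{x\notin S}\big|\nu_{S\cup\{x\}}(F)-\nu_S(F)\big|\le C\sum_xG_{\nu_S}(A,B+x)\le C/h .
\end{equation}

Now sample $\varphi$ from $\langle\cdot\rangle_{L,h,\delta}$ and put $p_x:=\delta\Psi_x/(1+\delta\Psi_x)$. Given $\varphi$, let the random set $S_s$ contain each $x$ independently with probability $sp_x$. Then $S_0=\emptyset$, and the conditional law of $\varphi$ given $S_1$ is $\nu_{S_1}$. So $\E\,\nu_{S_s}(F)$ equals $\langle F\rangle_{L,h}$ at $s=0$ and $\langle F\rangle_{L,h,\delta}$ at $s=1$. Differentiating the product measure of $S_s$ gives
\[
\frac{d}{ds}\E\,\nu_{S_s}(F)=\E\sum_{x\notin S_s}\frac{p_x}{1-sp_x}\big(\nu_{S_s\cup\{x\}}(F)-\nu_{S_s}(F)\big).
\]
Since $p_x/(1-sp_x)\le\delta\|\Psi\|_\infty$, the lemma follows from \eqref{eq:influence}.
\end{proof}

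\begin{proposition}\label{prop:Y}
The field $Y$ has the same law under all $\mu\in\G_\beta^*$. Moreover, $\mu(Q_y)=\mu^+(Q_y)$ for all $\mu\in\G_\beta$ and $y\sim o$.
\end{proposition}

\begin{proof}
Let $\mu\in\G_\beta^*$, let $V$ be as in \eqref{eq:types}, and fix $\eta>0$. We approximate $\Psi$ uniformly by a polynomial and apply Lemma \ref{lem:influence}. This gives $c>0$, independent of $h$ and $L$, such that
\[
\frac{\partial}{\partial\delta}\,L^{-d}\log\Big\langle\prod_x(1+\delta\Psi_x)\Big\rangle_{L,h}\le\langle\Psi\rangle_{L,h,\delta}\le\langle\Psi\rangle_{L,h}+\eta\qquad\text{for }0\le\delta\le ch .
\]
Integrating in $\delta$ and letting $L\to\infty$, we obtain
\[
p\big(h\varphi_o^2+\log(1+ch\Psi)\big)\le p(h\varphi_o^2)+ch\big(\mu_h(\Psi)+\eta\big).
\]
By \eqref{eq:var} the left-hand side is at least $hm^*+ch\,\mu(\Psi)-O(h^2)$. On the right, $p(h\varphi_o^2)=hm^*+o(h)$. We cancel $hm^*$, divide by $ch$, and let first $h\downarrow0$ and then $\eta\downarrow0$. The result is
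\begin{equation}\label{eq:onesided}
\mu(e^V)\le\mu^+(e^V).
\end{equation}

For $V$ of the second form, the two sides of \eqref{eq:onesided} are continuous in $(k_x)_{x\in B}$ and have the same finite Lebesgue integral. They are therefore equal everywhere. Since convolution with a Gaussian is injective, $(Y_x)_{x\in B}$ has the same law under $\mu$ and $\mu^+$.

For $V=tQ_y$ we let $t\to0$ from both sides and obtain $\mu(Q_y)=\mu^+(Q_y)$. By Theorem \ref{thm:mag}, every ergodic element of $\G_\beta$ is a rotation of an element of $\G_\beta^*$. Since $Q_y$ is rotation invariant, the identity extends to all of $\G_\beta$.
\end{proof}

\subsection{The first two components}

Consider the XY model in $\Z^d$ with weight $\exp\sum_{\{x,y\}}K_{xy}\cos(\theta_x-\theta_y)$, where $K_{xy}>0$ if $x\sim y$ and $K_{xy}=0$ otherwise. For finitely supported $a:\Z^d\to\Z$ we write $\hat\nu(a):=\nu(\exp(i\sum_xa_x\theta_x))$. We denote by $\delta_x$ the indicator of $x$, and we call $a$ \emph{neutral} if $\sum_xa_x=0$.

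Let $\nu^+_\Lambda$ be the measure in a finite set $\Lambda$ with boundary condition $\theta=0$. By Ginibre's inequality \cite{Gin}, $\hat\nu_\Lambda^+(a)$ is non-negative, non-decreasing in the couplings and non-increasing in $\Lambda$. Hence $\nu_\Lambda^+$ converges to a Gibbs measure $\nu^+$. For neutral $a$ we have $\hat\nu^+(a)>0$. To see this, compare with the free measure on a finite connected set containing the support of $a$. There the Fourier expansion has non-negative terms, and at least one is positive.

The next lemma is an inhomogeneous form of the criteria of \cite{BFL,MMP}. Its proof uses Ginibre's duplicate variables. We arrange them as a positive semi-definite kernel, in the manner of \cite{RS}.

\begin{lemma}\label{lem:XY}
Every Gibbs measure $\nu$ of this model satisfies $|\hat\nu(a)|\le\hat\nu^+(a)$ for all $a$. If $\hat\nu(a)=\hat\nu^+(a)$ whenever $a=\delta_x$ or $a=\delta_x-\delta_y$ with $x\sim y$, then $\nu=\nu^+$.
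\end{lemma}

\begin{proof}
In a finite set $\Lambda$, take independent configurations $\theta$ and $\theta'$ with boundary conditions $0$ and $\omega$. The substitution $\theta=\alpha-\alpha'$, $\theta'=\alpha+\alpha'$ preserves Haar measure, and
\begin{align*}
\cos(\theta_x-\theta_y)+\cos(\theta'_x-\theta'_y)&=2\cos(\alpha_x-\alpha_y)\cos(\alpha'_x-\alpha'_y),\\
\cos\theta_x+\cos(\theta_x'-\omega_y)&=2\cos(\alpha_x-\omega_y/2)\cos(\alpha'_x-\omega_y/2).
\end{align*}
The joint weight is thus a positive semi-definite kernel in $(\alpha,\alpha')$. We test it against $\exp(i\sum_x(a_x\alpha_x-b_x\alpha_x'))$, normalise, average $\omega$ with respect to $\nu$, and let $\Lambda\uparrow\Z^d$. This shows that there are vectors $v_a$ in a Hilbert space with
\begin{equation}\label{eq:gram}
(v_a,v_b)=\hat\nu^+\Big(\frac{a+b}2\Big)\,\hat\nu\Big(\frac{a-b}2\Big)\qquad\text{whenever }a\equiv b \pmod 2 .
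\end{equation}
In particular $\|v_a\|^2=\|v_{-a}\|^2=\hat\nu^+(a)$ and $(v_a,v_{-a})=\hat\nu(a)$. The first claim follows. Moreover, $a$ belongs to $\mathcal E:=\{a:\hat\nu(a)=\hat\nu^+(a)\}$ if and only if $v_a=v_{-a}$, so that $\mathcal E=-\mathcal E$.

If $a\in\mathcal E$, we take the scalar product of $v_{a+2c}$ with $v_a=v_{-a}$ and find
\[
\hat\nu^+(a+c)\,\hat\nu(c)=\hat\nu^+(c)\,\hat\nu(a+c).
\]
Hence $a+c\in\mathcal E$ whenever $a,c\in\mathcal E$ and $\hat\nu^+(c)>0$. Under the assumptions of the second claim, it follows that $\mathcal E$ contains all neutral $a$. If $\hat\nu^+(\delta_x)>0$ for some $x$, we can also take $c=\pm\delta_x$, and then $\mathcal E$ contains every $a$.

Suppose instead that $\hat\nu^+(\delta_x)=0$ for all $x$. With $\varphi=(\sin\theta,\cos\theta)$, the measure $\nu_\Lambda^+$ is admissible for $N=2$. By \eqref{eq:ward} and Proposition \ref{prop:cov},
\[
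\Big|\sum_xa_x\Big|\,\hat\nu_\Lambda^+(a)\le C\sum_{x:\,a_x\ne0}\sum_yh_y\,\nu_\Lambda^+(\varphi_x^1\varphi_y^1)=C\sum_{x:\,a_x\ne0}\hat\nu_\Lambda^+(\delta_x).
\]
The right-hand side tends to zero as $\Lambda\uparrow\Z^d$. So $\hat\nu^+(a)=\hat\nu(a)=0$ for all non-neutral $a$. In both cases all Fourier coefficients agree, and $\nu=\nu^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $\mu\in\G_\beta^*$. We write $(\varphi_x^1,\varphi_x^2)=\rho_x(\sin\theta_x,\cos\theta_x)$, where $\rho_x=(1-|Y_x|^2)^{1/2}$ is almost surely positive. By the DLR equations, the conditional law $\nu_Y$ of $\theta$ given $Y$ is almost surely a Gibbs measure of the XY model with $K_{xy}=\beta J_{xy}\rho_x\rho_y$. Let $\nu_Y^+$ be the corresponding plus measure. We define a translation-invariant measure $\tilde\mu$ by sampling $Y$ from $\mu$ and then $\theta$ from $\nu_Y^+$.

Both $\nu_Y$ and $\nu_Y^+$ are Gibbs measures for the same bounded couplings. Hence the densities of their marginals on a box of side $L$ differ by a factor of at most $e^{CL^{d-1}}$. For a local function $V$, Jensen's inequality then gives
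\[
\mu\Big(\exp\Big(\eps\sum_{x\in\Lambda_L}\tau_xV\Big)\Big)\ge\exp\big(\eps L^d\tilde\mu(V)-CL^{d-1}\big).
\]
Thus $p(\eps V)\ge\eps\tilde\mu(V)$, and \eqref{eq:var} yields $\tilde\mu(V)\le\max_{\mu'\in\G_\beta}\mu'(V)$. By the definition of $\G_\beta^*$ and by Proposition \ref{prop:Y}, we deduce that
\[
\tilde\mu(\varphi_x^2)\le\mu(\varphi_x^2),\qquad\tilde\mu(\varphi_x\cdot\varphi_y)\le\mu(\varphi_x\cdot\varphi_y)\quad\text{for }x\sim y .
\]
Conditionally on $Y$ the reverse inequalities hold, by the first part of Lemma \ref{lem:XY}. Hence, almost surely, $\Re\hat\nu_Y(a)=\hat\nu_Y^+(a)$ for all $a=\delta_x$ and all $a=\delta_x-\delta_y$ with $x\sim y$. Since $|\hat\nu_Y|\le\hat\nu_Y^+$, these coefficients are real. The second part of the lemma gives $\nu_Y=\nu_Y^+$.

Therefore $\mu$ is determined by the law of $Y$. By Proposition \ref{prop:Y} this law is the same throughout $\G_\beta^*$, which concludes the proof.
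\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:cont}}\label{sec:proof}

We now combine the results of Sections \ref{sec:mag} and \ref{sec:max}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:unique} and rotation invariance, for each $u\in\Sp$ there is exactly one $\mu\in\G_\beta$ with $u\cdot\mu(\varphi_o)=m^*$. We call it $\mu_\beta^u$. It is the unique maximiser of an affine function on $\G_\beta$, so it is ergodic. Property (i) follows from uniqueness and from $|\mu(\varphi_o)|\le m^*$. If $m^*=0$, then $\G_\beta^*=\G_\beta$, which proves (iii). By Theorem \ref{thm:mag} every ergodic element of $\G_\beta$ is one of the $\mu_\beta^u$. This proves (ii) for translation-invariant measures.

The measure $\mu^+=\mu_\beta^{\e_2}$ is a limit of admissible measures, so it satisfies Proposition \ref{prop:cov}. For polynomials $F$ and $F'$ in the spins of $A$ and $B$, we obtain
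\[
r^{-d}\sum_{x\in\Lambda_r}|\Cov_{\mu^+}(F,\tau_xF')|\le Cr^{-d}\sum_{x\in\Lambda_r}G_{\mu^+}(A,B+x).
\]
The right-hand side tends to zero by the ergodic theorem, because $\mu^+(\varphi_o^1)=0$. Hence each $\mu_\beta^u$ is weakly mixing. In particular, it is ergodic under every finite-index subgroup of $\Z^d$.

Finally, let $\mu$ be a Gibbs measure invariant under such a subgroup. It is absolutely continuous with respect to the average of its finitely many translates, and this average is a mixture of the $\mu_\beta^u$. The density is invariant under the subgroup, and so it is almost surely constant under each $\mu_\beta^u$. Thus $\mu$ is also a mixture of the $\mu_\beta^u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
By Theorem \ref{thm:main}, $\bar\mu_\beta$ is the only $O(N)$-invariant element of $\G_\beta$. Every limit point of $\langle\cdot\rangle_L$ is such an element, and so is every limit point of $\bar\mu_{\beta'}$ as $\beta'\to\beta$. This gives the convergence and the continuity in (i).

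An $O(N)$-invariant local function $F$ has the same mean throughout $\G_\beta$. By \eqref{eq:var}, $p(\eps F)=\eps\bar\mu_\beta(F)+o(\eps)$ as $\eps\to0$ from either side. The exponential Chebyshev inequality now gives (ii). The choice $F=\frac12\sum_yJ(y)Q_y$ shows that the pressure is differentiable in $\beta$, with continuous derivative $\bar\mu_\beta(F)$. This completes (i).

For (iii) we use the infrared bound \cite{FSS}. For even $L$ and non-zero $k$ in the dual torus, it states that
\[
\sum_{x\in\T_L}e^{ik\cdot x}\langle Q_x\rangle_L\le\frac{N}{\beta\,\omega(k)},\qquad\omega(k):=2\sum_{j=1}^d(1-\cos k_j).
\]
Put $\chi_r(k):=r^{-d}\sum_{x\in\Lambda_r}e^{ik\cdot x}$. By translation invariance, $\langle|M_r|^2\rangle_L-\langle|M_L|^2\rangle_L=\langle|M_r-M_L|^2\rangle_L$. Along even $L$, Parseval's identity gives
\begin{equation}\label{eq:IR}
\limsup_{L\to\infty}\,\langle|M_r-M_L|^2\rangle_L\le\frac{I_r}\beta,\qquad I_r:=N\int_{[-\pi,\pi]^d}\frac{|\chi_r(k)|^2}{\omega(k)}\frac{dk}{(2\pi)^d}.
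\end{equation}
Since $d\ge3$, dominated convergence shows that $I_r\to0$.

By (i), $\langle|M_r|^2\rangle_L\to\bar\mu_\beta(|M_r|^2)$. By the ergodic theorem this limit tends to $m^*(\beta)^2$ as $r\to\infty$. Hence $\langle|M_L|^2\rangle_L\to m^*(\beta)^2$, and
\[
0\le\bar\mu_\beta(|M_r|^2)-m^*(\beta)^2\le I_r/\beta .
\]
So $(m^*)^2$ is a locally uniform limit of continuous functions of $\beta$, and $m^*$ is continuous. Every limit point of $\mu^u_{\beta'}$ as $\beta'\to\beta$ then lies in $\G_\beta$ and has magnetisation $m^*(\beta)u$. It is therefore equal to $\mu_\beta^u$. The last claim follows because $0<\beta_c<\infty$, by high-temperature uniqueness and \cite{FSS}.
\end{proof}

\appendix
\section{Implications for the random walk loop soup}

In this appendix we prove Theorem \ref{thm:loops}. We define
\[
T:=\frac\beta2\sum_{y\sim o}\big(\varphi_o^2\varphi_y^2-\varphi_o^1\varphi_y^1\big),\qquad T_r:=r^{-d}\sum_{x\in\Lambda_r}\tau_xT,\qquad\vartheta(\beta):=\mu_\beta^{\e_2}(T).
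\]
We will show that the limit in the theorem equals $2\vartheta(\beta)^2/(N+2)$. The prefactor agrees with the Poisson--Dirichlet prediction discussed in \cite{BU}.

\begin{proof}[Proof of Theorem \ref{thm:loops}]
Give each loop an independent uniform colour in $\{1,\dots,N\}$, and let $\mathcal N_a$ be the total length of the loops of colour $a$. Put $\mathcal E_a:=\beta\sum_{\{x,y\}}J_{xy}\varphi_x^a\varphi_y^a$. The representation of \cite{BFS} gives
\begin{equation}\label{eq:BFS}
E_{L,\beta}\Big(\prod_az_a^{\mathcal N_a}\Big)=\Big\langle\exp\sum_a(z_a-1)\mathcal E_a\Big\rangle_L .
\end{equation}
To check this, replace $U(n_x)$ by $s_x^{n_x}$, with $s_x>0$ small. The unnormalised sum over coloured loops is then $\prod_a\det(1-\beta z_a\operatorname{diag}(s)J)^{-1/2}$. This is the mean of $\exp\sum_az_a\mathcal E_a$ for independent centred Gaussian spins with covariances $s_x$ times the identity. The spherical mean of a homogeneous polynomial of degree $2n$ is $U(n)$ times its standard Gaussian mean. Comparing coefficients in $(s_x)$ proves \eqref{eq:BFS}.

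Differentiating \eqref{eq:BFS} twice, we find
\begin{equation}\label{eq:second}
\frac2N\,E_{L,\beta}\Big(\sum_i|\ell_i|^2\Big)=E_{L,\beta}\big((\mathcal N_2-\mathcal N_1)^2\big)=L^{2d}\langle(T_L)^2\rangle_L+O(L^d).
\end{equation}
By Theorem \ref{thm:main}(i), $\mu_\beta^u(T)=\vartheta\,((u^2)^2-(u^1)^2)$. By Theorem \ref{thm:main}(iii), $\vartheta=0$ when $m^*=0$. In all cases there is therefore a quadratic form $q$ with $\mu_\beta^u(T)=q(m^*u)$. The ergodic theorem gives $\bar\mu_\beta(|T_r-q(M_r)|)\to0$ as $r\to\infty$. By translation invariance,
\[
\langle|T_L-q(M_L)|\rangle_L\le\langle|T_r-q(M_r)|\rangle_L+C\langle|M_r-M_L|\rangle_L .
\]
We let $L\to\infty$ and then $r\to\infty$. By Theorem \ref{thm:cont}(i) and \eqref{eq:IR}, the left-hand side tends to zero. The same two facts show that $M_L$ converges in law to $m^*u$, with $u$ uniform on $\Sp$. Hence
\[
\langle(T_L)^2\rangle_L\longrightarrow\vartheta^2\int_{\Sp}\big((u^2)^2-(u^1)^2\big)^2du=\frac{4\vartheta^2}{N(N+2)} .
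\]
Together with \eqref{eq:second}, this identifies the limit. It is continuous in $\beta$ by Theorem \ref{thm:cont}(iii).

It remains to show that $\vartheta>0$ when $m^*>0$. In the notation of the proof of Theorem \ref{thm:unique},
\[
\vartheta=\frac\beta2\sum_{y\sim o}\mu^+\big(\rho_o\rho_y\,\hat\nu_Y^+(\delta_o+\delta_y)\big),\qquad m^*=\mu^+\big(\rho_o\,\hat\nu_Y^+(\delta_o)\big),
\]
and all Fourier coefficients of $\nu_Y^+$ are non-negative. Integration by parts in $\theta_o$ gives
\[
\hat\nu_Y^+(\delta_o)=\frac12\sum_{y\sim o}K_{oy}\big(\hat\nu_Y^+(\delta_y)-\hat\nu_Y^+(2\delta_o-\delta_y)\big).
\]
So, whenever $\hat\nu_Y^+(\delta_o)>0$, some neighbour $y$ has $\hat\nu_Y^+(\delta_y)>0$. We apply \eqref{eq:gram} with $\nu=\nu_Y^+$, $a=\delta_o+\delta_y$ and $b=\delta_o-\delta_y$. It gives $(v_a,v_b)>0$, and hence $\hat\nu_Y^+(\delta_o+\delta_y)=\|v_a\|^2>0$. If $m^*>0$, this happens with positive probability, and so $\vartheta>0$.
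\end{proof}

\end{document}
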